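\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\G{\mathbb{G}}
\def\bH{\mathbb{H}}
\def\N{\mathbb{N}}
\def\M{\mathbb{M}}
\def\Pr{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\x{\mathbf{x}}
\def\hf{\mathfrak{h}}
\def\kf{\mathfrak{k}}
\def\ve{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Zcl}{Zcl}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{A uniform affine sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{20G35, 11N35}
\begin{abstract}
Let a finitely generated group of rational matrices have Levi-semisimple Zariski closure. We show that on each of its orbits a polynomial of degree $d$ has saturation number at most $Cd(\delta^{-1}+\log 2d)$, where $\delta$ is the growth exponent of the group and $C$ depends only on the Zariski closure. No spectral gap appears in this bound, and it does not change on passing to a subgroup of finite index. We prove that uniformity over such subgroups fails whenever the closure is not Levi-semisimple. In that case we reduce saturation to a question on a virtually abelian quotient.
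\end{abstract}
\maketitle

\section{Introduction}
The aim of this paper is to make the saturation theorem of Salehi Golsefidy and Sarnak \cite{SS} uniform in the group, and to show that their hypothesis is exactly the condition under which a uniform theorem can hold. We first recall the setting, which goes back to Bourgain, Gamburd and Sarnak \cite{BGS}. Let $\Gamma$ be a finitely generated subgroup of $\SL_n(\Q)$, let $\G=\Zcl(\Gamma)$ be its Zariski closure, and put $\Gamma^\circ=\Gamma\cap\G^\circ$, where $\G^\circ$ is the identity component. (Any group of affine motions takes this form after two coordinates are added.) Let $\cO=\Gamma v$ with $v\in\Q^n$, and let $f$ be a rational polynomial which does not vanish identically on any irreducible component of $\Zcl(\cO)$.

For a finite set $S$ of primes and $y\in\Q$, let $\Omega_S(y)$ be the number of prime factors of $y$ outside $S$, counted with multiplicity, with $\Omega_S(0)=\infty$. The \emph{saturation number} $r(\cO,f)$ is the least $r$ such that, for some finite $S$, the set
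\[
\{y\in\cO\mid \Omega_S(f(y))\le r\}
\]
is Zariski dense in $\Zcl(\cO)$. We define $r(\Gamma,f)$ in the same way when $f$ is a polynomial in the matrix entries. The group $\G$ is \emph{Levi-semisimple} if $\G^\circ$ has no non-trivial character. Theorem 1 of \cite{SS} says that $r(\cO,f)<\infty$ in this case.

The bound which comes from that proof depends on the spectral gap of the congruence quotients of $\Gamma$ and on the size of the generators. Good bounds are known when $\Gamma$ is large. Nevo and Sarnak \cite{NS} treat congruence lattices. For Fuchsian and Kleinian groups whose limit set has large enough dimension, one has the explicit gaps of Gamburd \cite{Ga}, Magee \cite{Ma} and Calder\'on and Magee \cite{CM}. In special problems with dimension near its maximum, Bourgain and Kontorovich \cite{BK} go beyond what a gap can give. We show that for every $\Gamma$, however thin, the rate of growth is all that matters.

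Let $\hgt(\gamma)$ be the operator norm of $\gamma$ times the least common denominator of its entries. The \emph{growth exponent} of $\Gamma$ is
\[
\delta=\delta(\Gamma)=\min_{\varpi}\ \liminf_{T\to\infty}\frac{\log\#\{\varpi(\gamma)\mid \gamma\in\Gamma^\circ,\ \hgt(\gamma)\le T\}}{\log T},
\]
where $\varpi$ runs over the projections of $\G^\circ$ onto its $\Q$-simple adjoint quotients. It is positive by the Tits alternative. If $\G^\circ$ is solvable there is no such quotient and we put $\delta^{-1}=0$. Otherwise $\delta\le n^2+1$. For a Zariski dense subgroup of $\SL_2(\Z)$, $\delta$ is twice the Hausdorff dimension of the limit set.

\begin{thm}\label{t:orbit}
Suppose that $\G$ is Levi-semisimple and that $f$, as above, has degree at most $d\ge1$. Then
\[
r(\cO,f)\le C\,d\left(\frac1{\delta(\Gamma)}+\log 2d\right),
\]
where $C$ depends only on the subgroup $\G^\circ$ of $\SL_n$.
\end{thm}

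Neither $\G^\circ$ nor $\delta$ changes when $\Gamma$ is replaced by a subgroup of finite index, congruence or not. So the bound is uniform over such subgroups, just as Brun's bound is uniform over arithmetic progressions. That the condition on $\G$ is necessary is supported in \cite[Appendix]{SS} and \cite{KL} by probabilistic models. For uniform saturation it can be proved.

\begin{thm}\label{t:iff}
The following are equivalent.
\begin{enumerate}
\item $\G$ is Levi-semisimple.
\item For every $f\in\Q[\G]$ which vanishes identically on no component of $\G$, the numbers $r(\Gamma',f)$ are bounded as $\Gamma'$ runs over the subgroups of finite index in $\Gamma$.
\end{enumerate}
\end{thm}

\begin{remark}
\begin{enumerate}
\item Suppose that $\Gamma$ has a symmetric generating set of height at most $h\ge2$. Breuillard's uniform Tits alternative \cite{Br} gives two words of bounded length whose images generate a free subgroup of $\varpi(\Gamma^\circ)$. So $\delta^{-1}\ll_\G\log h$, and $r(\cO,f)\ll_\G d\log(dh)$.
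\item The term $d/\delta$ is, up to the constant, the most that a level of distribution can give. The non-zero values of $f$ at $N$ matrices of height at most $T$ have $O(N\log T)$ prime factors altogether, so they are not equidistributed to moduli much larger than $N$. For simple $\G$ one has about $T^\delta$ matrices and values of size up to $T^d$, and our proof reaches moduli $T^{c\delta}$.
\item Two natural questions are not settled here. We do not know whether $r(\cO,f)$ is bounded independently of $\delta$, as the analogue of Schinzel's hypothesis in \cite{BGS} suggests. Nor do we exhibit a single pair with $r(\Gamma,f)=\infty$. We have not computed $C$.
\end{enumerate}
\end{remark}

We now describe the proof. Theorem~\ref{t:orbit} is deduced from a statement which assumes nothing about $\G$. Let $\G^1$ be the common kernel of the characters of $\G^\circ$, and let $\N$ be the identity component of $\Zcl(\Gamma\cap\G^1)$. Then $\N\supseteq[\G^\circ,\G^\circ]$, and $\N=\G^\circ$ if $\G$ is Levi-semisimple. For $S$ so large that $f(\Gamma)$ lies in the ring $\Z_S$ of $S$-integers, put
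\[
f^\flat(\gamma)=\gcd\{f(\gamma y)\mid y\in\Gamma\cap\N\}\in\Z_S .
\]
This is a function, defined up to units, on the virtually abelian group $\Gamma/(\Gamma\cap\N)$. Define $r^\flat(\Gamma,f)$ like $r(\Gamma,f)$, with $f^\flat$ in place of $f$.

\begin{thm}\label{t:general}
For every finitely generated $\Gamma\subseteq\SL_n(\Q)$ and every $f$ of degree at most $d$,
\[
r^\flat(\Gamma,f)\le r(\Gamma,f)\le r^\flat(\Gamma,f)+C\,d\,(\delta^{-1}+\log 2d),
\]
where $C$ depends only on $\G^\circ$. If $f$ vanishes identically on no coset $g\N$ with $g\in\G(\C)$, then $r^\flat(\Gamma,f)=0$.
\end{thm}

For example, the trace and the product of the entries saturate on every finitely generated Zariski dense subgroup of $\GL_m(\Q)$, $m\ge2$. This case is not covered by \cite{SS}.

As in \cite{SS}, we fibre over the last term $\bH$ of the derived series of $\G^\circ$, which is called the \emph{perfect core}. For a $\Q$-subgroup $\M$ of $\SL_n$, say that $f$ is \emph{$S$-primitive on $\M$} if its values on $\M(\Z_S)=\M(\Q)\cap\SL_n(\Z_S)$ generate the $\Z_S$-module $\Z_S$. Most of the work goes into the next theorem.

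\begin{thm}\label{t:perfect}
Suppose that $\bH\ne1$. For every $d$ there is a finite set $S_0=S_0(\Gamma,d)$ of primes with the following property. Let $S\supseteq S_0$ be finite, and let $f$ have degree at most $d$ and be $S$-primitive on $\bH$. Suppose that the divisor of $f$ on $\bH$ has at most $t\ge1$ components over $\Q$, counted with multiplicity. Then
\[
\{\gamma\in\Gamma\cap\bH\mid\Omega_S(f(\gamma))\le C(d/\delta+t\log 2t)\}
\]
is Zariski dense in $\bH$, where $C$ depends only on $\G^\circ$.
\end{thm}

This has the same shape as the bound $O(d+t\log2t)$ which the weighted sieve gives for a polynomial in one variable with $t$ distinct irreducible factors \cite[Chapter 10]{HR}.

In place of a random walk we sieve a convolution of measures taken from balls of many different radii. Section~\ref{s:I} turns growth into non-concentration on subvarieties. Section~\ref{s:II} reduces these measures modulo primes and shows that they escape from subgroups for most primes. The idea of averaging over the prime is due to Breuillard and Gamburd \cite{BrG} and was developed by Becker and Breuillard \cite{BB2}, who prove uniform expansion outside a sparse set of primes. A sieve cannot ignore the exceptional primes, since they may divide $f(\gamma)$ often. We rule this out by an amplification argument (Proposition~\ref{p:amp}). Section~\ref{s:III} passes to composite moduli by the method of Bourgain and Gamburd \cite{BG}, losing only a power of the number of prime factors. Section~\ref{s:IV} shows that the Brun--Hooley sieve \cite{FH} can afford this loss. The spectral gap of $\Gamma$ is used only to make error terms small, and its size does not affect $r$. The remaining sections prove Theorems~\ref{t:orbit}, \ref{t:iff} and \ref{t:general}.

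We end with notation. The constants $C$, $c$ and those in $\ll$ depend only on $\G^\circ$, unless a subscript says otherwise. The constants $\ve,\ve_0,\ve_1$ and the meaning of ``large'' may depend on $\Gamma$ and on the other fixed data. For a ring $R$, $R[\x]_e$ denotes the polynomials of degree at most $e$ in the matrix entries, and $m_e$ is its rank. It is invariant under translations by $\SL_n(R)$. The degree of a closed subset of affine space is the sum of the degrees of its components. A \emph{measure} is a finitely supported probability measure, its height is the largest height of a point of its support, and $\sigma^{(l)}$ is its $l$-th convolution power. Reduction modulo $q$ is $\pi_q$. We often use that $\hgt(\gamma\gamma')\le\hgt(\gamma)\hgt(\gamma')$, that $\hgt(\gamma^{-1})\le\hgt(\gamma)^n$, and that the numerator of $f(\gamma)$ is $O_f(\hgt(\gamma)^{\deg f})$.

\section{The perfect case I.}\label{s:I}
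In this section we construct measures of small height which avoid subvarieties. Until the end of Section~\ref{s:IV} we assume that $D=\dim\bH>0$. The groups $\bH$ and $\G^\circ$ have the same $\Q$-simple adjoint quotients.

The group $\Gamma\cap\bH$ contains a derived subgroup of $\Gamma^\circ$ which is dense in $\bH$. It also contains a finitely generated dense subgroup. Indeed, take a finitely generated subgroup whose closure has the largest dimension. The identity component $\M$ of this closure is normal in $\bH$. The image of $\Gamma\cap\bH$ in $(\bH/\M)(\Q)$ is locally finite, hence finite by Minkowski's theorem, so $\M=\bH$.

Let $\bH_p$ be the reduction of $\bH$ modulo $p$, let $\hf_p$ be its Lie algebra, and let $G_p$ be the subgroup of $\bH_p(\F_p)$ generated by the elements of order $p$. There are a finitely generated dense subgroup $\Lambda_0$ of $\Gamma\cap\bH$ and a number $p_0$, exceeding all primes in the denominators of $\Gamma$, such that the following hold for $p>p_0$.
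\begin{enumerate}
\item[(F1)] $\bH_p$ is smooth and connected, with the same dimension and degree as $\bH$, and $\hf_p$ is perfect. We have $p^D\ll|G_p|\le p^{D+1}$. The group $G_p$ is perfect, and its simple quotients are of Lie type in characteristic $p$ and of bounded rank. Its non-trivial irreducible representations have dimension at least $p^{1/2}$, so its proper subgroups have index at least $p^{1/2}$.
\item[(F2)] The closure of $\Lambda_0$ in $\prod_{p>p_0}\SL_n(\Z_p)$ is the product of the preimages of $G_p$ in $\bH(\Z_p)$.
\item[(F3)] There is a measure $\omega$ on $\Lambda_0$ such that $\|\rho(\omega)\|\le\frac12$ for every unitary representation $\rho$ of $\pi_q(\Lambda_0)$ without invariant vectors, where $q$ is any cube-free product of primes exceeding $p_0$.
\end{enumerate}
The first two follow from strong approximation \cite{No} in the simply connected cover of $\bH$ and from \cite{LS}; see \cite[Section 3]{SV}. The third is \cite[Theorem 1]{SV} for square-free $q$ and \cite[Theorem 1]{SG} in general, with $\omega$ a power of a lazy symmetric measure on generators. We also use three standard facts about degrees; see \cite{He}. Degree is submultiplicative under intersection. An irreducible variety of degree $e$ is the zero set of polynomials of degree at most $e$. A closed set over $\overline\F_p$ of dimension $l$ and degree $e$ has at most $ep^l$ points over $\F_p$.

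Put
\[
\Lambda=\{\gamma\in\Gamma\cap\bH\mid\pi_p(\gamma)\in G_p\text{ for all }p>p_0\}.
\]
This is a normal subgroup of $\Gamma$ containing $\Lambda_0$. For square-free $q$ with prime factors exceeding $p_0$, its reduction is $G_q=\prod_{p\mid q}G_p$.

The next lemma passes from subgroups to subvarieties. A reduction of this kind also underlies \cite[Theorem 1.3]{BB1}.

\begin{lem}\label{l:var}
Let $\bH'$ be $\bH$ over $\C$ or $\bH_p$ over $\overline\F_p$, and let $\Delta\ge1$ and $\eta\le1$. Suppose that a measure $\sigma$ on $\bH'$ gives mass at most $\eta$ to every left coset of $\Stab(W)=\{g\mid gW=W\}$, for every irreducible closed $W\subsetneq\bH'$ of degree at most $\Delta^{2^D}$. Then $\sigma^{(D)}(V)\ll_\Delta\eta^{2^{-D}}$ for every closed $V\subsetneq\bH'$ of degree at most $\Delta$.
\end{lem}
\begin{proof}
We show by induction on $l\le D$ that $\sigma^{(l)}(V)\ll_\Delta\eta^{2^{-l}}$ if $\dim V<l$ and $\deg V\le\Delta^{2^{D-l}}$. For $l=0$ the set $V$ is empty. For $l\geq1$ we may assume that $V$ is irreducible. Let $x,x',y$ be independent, with laws $\sigma,\sigma,\sigma^{(l-1)}$. By Cauchy--Schwarz,
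\[
\Pr(xy\in V)^2\le\Pr(y\in x^{-1}V\cap x'^{-1}V).
\]
The two translates coincide only if $x'\in x\Stab(x^{-1}V)$, which has probability at most $\eta$. Otherwise they meet in dimension less than $l-1$ and degree at most $(\deg V)^2$, and the induction hypothesis applies.
\end{proof}

\begin{prop}\label{p:spread}
Fix $e_0\ge1$. For every large $Y$ there is a measure $\nu$ on $\Lambda$, of height at most $Y^{C/\delta}$ with $C=C(\G^\circ,e_0)$, such that $\nu(\{\phi=0\})\le1/Y$ for every $\phi\in\Q[\x]_{e_0}$ which is not identically zero on $\bH$.
\end{prop}
\begin{proof}
Put $\Delta=e_0\deg\bH$, $e=\Delta^{2^D}$ and $Z=Y^{2^{D+1}}$. Call a subgroup of $\Lambda$ \emph{closed} if it is the zero set in $\Lambda$ of a subspace of $\C[\x]_e$. Intersections and conjugates of closed subgroups are closed, and a strictly decreasing chain of them has at most $m_e$ terms. If $W$ is as in Lemma~\ref{l:var}, then $\Lambda\cap\Stab(W)$ is closed, since it is defined by the conditions $gw\in W$ for $w\in W$. It is proper because $\Lambda$ is dense. So it suffices to find a measure $\sigma$ on $\Lambda$, of height $Z^{O(1/\delta)}$, which gives mass at most $1/Z$ to each left coset of each proper closed subgroup. Then $\nu=\sigma^{(D)}$ will do.

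By density we can choose $g_1,\dots,g_M\in\Lambda_0$, with $M$ bounded in terms of $\G^\circ$ and $e_0$, having two properties. An element of $\C[\x]_{ne}$ which vanishes at all $g_i$ vanishes on $\bH$. For each $\varpi$, the matrices $\Ad\varpi(g_i)$ have the same linear span as $\Ad\varpi(\bH)$, so that only the identity of $\varpi(\bH)$ commutes with all $\varpi(g_i)$.

Fix $\varpi$ and define $T$ by $T^{\delta/2}=(2Z^{m_e})^M$. The elements $\gamma\in\Gamma^\circ$ of height at most $T$ have at least $T^{\delta/2}$ images under $\varpi$. The tuple $(\varpi(\gamma g_i\gamma^{-1}))_{i\le M}$ determines $\varpi(\gamma)$. Hence some coordinate takes at least $2Z^{m_e}$ values. This gives a set $A\subseteq\Lambda$ of at least $2Z^{m_e}$ elements, of height $O_\Gamma(T^{n+1})$, on which $\varpi$ is injective.

We refine the pair $(A,B)$, starting from $B=\Lambda$. Suppose that $B'\not\supseteq B$ is a closed subgroup and that a coset $aB'$, with $a\in A$, contains more than $|A|/Z$ elements of $A$. Then we replace $(A,B)$ by $(a^{-1}A\cap B',B\cap B')$. This stops after at most $m_e$ steps, at a pair $A_\varpi\subseteq B_\varpi$ with the following property:
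\begin{equation}\label{e:regular}
|A_\varpi\cap yB'|\le|A_\varpi|/Z\quad\text{for all $y\in\Lambda$ and all closed }B'\not\supseteq B_\varpi .
\end{equation}
The set $A_\varpi$ has at least two elements, and it lies in the original set $A$ or in a translate of $A$ by the inverse of one of its elements. So it has height $T^{O(1)}$, and $\varpi(B_\varpi)\ne1$.

List the pairs $(g_iA_\varpi g_i^{-1},g_iB_\varpi g_i^{-1})$, for all $i$ and $\varpi$, as $(A_1,B_1),\dots,(A_R,B_R)$. Each of them satisfies \eqref{e:regular}. We claim that a closed subgroup $B'$ containing every $B_l$ equals $\Lambda$. If $\phi\in\C[\x]_e$ vanishes on $B'$ and $b\in B_\varpi$, then $g\mapsto\phi(gbg^{-1})$ has degree at most $ne$ and vanishes at all $g_i$, hence on $\bH$. So $B'$ contains the normal subgroup of $\Lambda$ generated by the $B_\varpi$. The Zariski closure $\M$ of this subgroup is a normal $\Q$-subgroup of $\bH$ which no $\varpi$ kills. Thus the connected perfect group $\bH/\M$ has no $\Q$-simple adjoint quotient, and it is trivial. So $B'$ is dense and closed, which proves the claim.

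Let $\sigma$ be the law of $x_R\cdots x_1$, where the $x_l$ are independent and uniform on $A_l$. Given a proper closed $B'$, let $l$ be least with $B_l\not\subseteq B'$. Then $x_R\cdots x_1\in yB'$ if and only if $x_l\in(x_R\cdots x_{l+1})^{-1}yB'$. By \eqref{e:regular} this has probability at most $1/Z$.
\end{proof}

\section{The perfect case II.}\label{s:II}
In this section we reduce modulo a large prime $p$. For a measure $\sigma$ on $\Lambda$ or on $G_p$, let $a(\sigma,p)$ be the largest mass which it gives to a coset of a proper subgroup of $G_p$. Let $b_e(\sigma,p)$ be the largest mass which it gives to the zero set of a polynomial in $\F_p[\x]_e$ not identically zero on $G_p$. Neither quantity increases when $\sigma$ is convolved, on either side, with another measure.

For $p$ large in terms of $e$, counting points shows that no translate of $G_p$ lies in a proper closed subset of $\bH_p$ of degree $O_e(1)$. So the stabilizers in Lemma~\ref{l:var} meet $G_p$ in proper subgroups, and
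\begin{equation}\label{e:ba}
b_e(\sigma^{(D)},p)\ll_e a(\sigma,p)^{2^{-D}}.
\end{equation}
For a converse we need the following consequence of Nori's work.

\begin{lem}\label{l:nori}
There is $e_0=e_0(n)$ such that, for large $p$, every maximal subgroup of $G_p$ is the zero set in $G_p$ of a subspace of $\F_p[\x]_{e_0}$. In particular $a(\sigma,p)\le b_{e_0}(\sigma,p)$.
\end{lem}
\begin{proof}
For $H\le G_p$, let $H^+$ be the subgroup generated by the elements $x\in H$ of order $p$. Let $\mathbb{K}$ be the algebraic group generated by the corresponding one-parameter groups $u\mapsto\exp(u\log x)$. By \cite[Theorems B and C]{No}, $H^+=\mathbb{K}(\F_p)^+$, and $H/H^+$ has an abelian normal subgroup of index $O_n(1)$. So there is $l=l(n)$ with $[x^l,y^l]\in H^+$ for all $x,y\in H$. Also $\mathbb K\subseteq\bH_p$, because a defining equation of $\bH_p$ restricts on each of these one-parameter groups to a polynomial of degree less than $p$ with $p$ roots.

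Let $e_0$ be large in terms of $n$, and let $E$ be the space of polynomials in $\F_p[\x]_{e_0}$ which vanish on $H$. Suppose that they all vanish on $G_p$, and hence on $\bH_p$. We show that $H=G_p$. Let $\kf\subseteq\hf_p$ be the span of the logarithms of the elements of order $p$ in $H$. It is invariant under $H$, hence under $\bH_p$, so it is an ideal. Therefore $H^+$ acts trivially on $\hf_p/\kf$. The condition that $[x^l,y^l]$ acts trivially on $\hf_p/\kf$ has degree $O_n(1)$ in each of $x$ and $y$. It holds on $H\times H$, hence on $G_p\times G_p$. Since $G_p$ is perfect and is generated by $l$-th powers, it acts trivially on $\hf_p/\kf$. So does $\bH_p$, and thus $\kf\supseteq[\hf_p,\hf_p]=\hf_p$. It follows that $\mathbb K=\bH_p$ and $H=G_p$.

Now let $H$ be maximal. We have shown that the zero set $Z$ of $E$ in $G_p$ is a proper subset. If $g\in Z$ and $\phi\in E$, then $\phi(gh)=0$ for all $h\in H$, since $E$ is invariant under right translation by $H$. So $\phi(g\,\cdot)\in E$, which shows that $Z$ is closed under multiplication. Thus $Z$ is a proper subgroup containing $H$, and $Z=H$.
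\end{proof}

The next lemma is the usual flattening lemma of \cite{BG}, at an arbitrary scale $\eta$.

\begin{lem}\label{l:flatten}
Let $L$ be a simple quotient of $G_p$, and let $\eta>0$ be less than a small constant. Let $\tau$ be a symmetric measure on $L$ which gives mass at most $\eta$ to each coset of each proper subgroup. If $\|\tau\|_2^2\ge(\eta|L|)^{-1}$, then $\|\tau*\tau\|_2\le\eta^c\|\tau\|_2$.
\end{lem}
\begin{proof}
Suppose not, and put $R=\eta^{-c}\ge2$. The weighted Balog--Szemer\'edi--Gowers lemma \cite[\S1.4]{T} gives $Q\subseteq L$ and $x\in L$ such that
\[
|Q^3|\le R^{C}|Q|,\qquad R^{-C}\le|Q|\,\|\tau\|_2^2\le R^{C},\qquad\tau(xQ)\ge R^{-C},
\]
with $C$ absolute. If $c$ is small, then $\tau(xQ)>\eta$, so $Q$ generates $L$. Also $|Q^3|\le R^{2C}\eta|L|<|L|$. The product theorem \cite{BGT,PS} now gives $|Q^3|\ge|Q|^{1+c'}$, with $c'>0$ depending only on the rank. But $\|\tau\|_2^2\le\eta$, so $|Q|\ge R^{-C}/\eta$. For small $c$ this contradicts $|Q^3|\le R^C|Q|$.
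\end{proof}

\begin{prop}\label{p:amp}
For every $A\ge1$ there are positive $K,\theta,\eta_0$, depending only on $A$ and $\G^\circ$, such that the following holds for large $p$. If $\sigma$ is symmetric, $a(\sigma,p)\le\eta$ and $p^{-\theta}\le\eta\le\eta_0$, then $a(\sigma^{(K)},p)\le\eta^A$.
\end{prop}
\begin{proof}
Put $m=m_{e_0}$, $B=m(A+1)+1$ and $\theta=1/(B+1)$. It is enough to treat the cosets of a maximal subgroup $H$. Let $N$ be the kernel of the action of $G_p$ on $\Xi=G_p/H$, and let $L$ be a simple quotient of $G_p/N$. Since $|L|\ge p\ge\eta^{-B-1}$, we may apply Lemma~\ref{l:flatten} repeatedly to the image $\tau$ of $\sigma$ in $L$, until $\|\tau\|_2^2\le\eta^B$. This takes $O_A(1)$ steps. As $\|\tau*\tau\|_\infty\le\|\tau\|_2^2$, there is $K_1=O_A(1)$ such that
\begin{equation}\label{e:core}
\sigma^{(K_1)}(gN)\le\eta^B\quad\text{for all }g\in G_p.
\end{equation}
We claim that for $x\in\Xi$ and $Y\subseteq\Xi$ with $|Y|\le\eta^{-A-1}$,
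\begin{equation}\label{e:smallset}
\sigma^{(K_1+D)}(\{g\mid gx\in Y\})\le\eta^c,\qquad c=2^{-D-1}/m .
\end{equation}
Let $g,h_1,\dots,h_m$ be independent, where $g$ has law $\sigma^{(K_1)}$ and each $h_i$ has law $\sigma^{(D)}$. By H\"older's inequality,
\[
\Pr(gh_1x\in Y)^m\le\Pr(gh_ix\in Y\text{ for all }i).
\]
Let $T_i$ be the pointwise stabilizer of $h_1x,\dots,h_ix$, with $T_0=G_p$. By Lemma~\ref{l:nori} each $T_i$ is the zero set of a subspace of $\F_p[\x]_{e_0}$, so this chain drops fewer than $m$ times. Suppose that $T_i\ne N$ and pick $k\in T_i\setminus N$. Some conjugate of $k$ moves $x$. So there is $\phi\in\F_p[\x]_{e_0}$, vanishing on the stabilizer of $x$, such that $h\mapsto\phi(h^{-1}kh)$ is not identically zero on $G_p$. If $T_{i+1}=T_i$, then $h_{i+1}$ is a zero of this polynomial. By \eqref{e:ba} we get
\[
\Pr(T_m\ne N)\le m\,b_{ne_0}(\sigma^{(D)},p)\ll\eta^{2^{-D}}.
\]
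If $T_m=N$, the elements $g$ with $gh_ix\in Y$ for all $i$ form at most $|Y|^m$ cosets of $N$. By \eqref{e:core} they have mass at most $\eta$. This proves \eqref{e:smallset} for small $\eta_0$.

For a measure $\tau$ on $G_p$ put $\alpha(\tau)=\max_{x,y\in\Xi}\tau(\{g\mid gx=y\})$. For fixed $y$, the numbers $\tau(\{g\mid gz=y\})$, $z\in\Xi$, have sum $1$. So they exceed $\eta^{A+1}$ only on a set $Y$ of size at most $\eta^{-A-1}$. By \eqref{e:smallset},
\[
\alpha(\tau*\sigma^{(K_1+D)})\le\eta^{A+1}+\eta^c\alpha(\tau).
\]
After $\lceil(A+1)/c\rceil$ iterations we reach $\alpha\le3\eta^{A+1}\le\eta^A$.
\end{proof}

Put $Y_j=2^{2^j}$. For $j$ at least some $j_0$, let $\nu_j$ be given by Proposition~\ref{p:spread} with $Y=Y_j$ and with $e_0$ from Lemma~\ref{l:nori}. Let $\check\nu_j$ be its image under inversion, and define
\[
\sigma_j=\nu_j*\cdots*\nu_{j_0}*\check\nu_{j_0}*\cdots*\check\nu_j .
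\]
This measure is symmetric and has height at most $Y_j^{C/\delta}$. For large $p$, define $j(p)$ by $Y_{j(p)-1}<p\le Y_{j(p)}$, and put $a_p=a(\sigma_{j(p)},p)$. Then $a(\sigma_j,p)\le a_p$ whenever $p\le Y_j$. Let $\phi_1,\dots,\phi_s\in\Z[\x]_{e_0}$ restrict to a $\Z$-basis of the group of restrictions of $\Z[\x]_{e_0}$ to $\bH$.

\begin{lem}\label{l:moment}
There is $\ve>0$ such that $a_p\le p^{-\ve}$ for large $p$. Moreover $\sum_pa_p^{4s}<\infty$.
\end{lem}
\begin{proof}
Let $x_1,\dots,x_s$ be independent with law $\nu_j$, and put $\Phi=\det(\phi_i(x_k))$. By Proposition~\ref{p:spread}, each column lies in the span of the earlier ones with probability at most $1/Y_j$. So $\Pr(\Phi=0)\le s/Y_j$. Let $\theta_j(p)$ be the probability that $\Phi$ is non-zero and divisible by $p$. The numerator of $\Phi$ is at most $Y_j^{C_1}$ in absolute value, for some $C_1=C_1(\Gamma)\ge1$. Hence
\[
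\theta_j(p)=0\ \text{ for }p>Y_j^{C_1},\qquad\sum_p\theta_j(p)\ll_\Gamma\log Y_j .
\]
A polynomial in $\F_p[\x]_{e_0}$ which is not identically zero on $G_p=\pi_p(\Lambda)$ agrees there with a non-trivial combination of the $\phi_i$. If it vanishes at $x_1,\dots,x_s$, then $p\mid\Phi$. So for $j_0\le j\le j(p)$, Lemma~\ref{l:nori} gives
\begin{equation}\label{e:det}
a_p^s\le b_{e_0}(\nu_j,p)^s\le s/Y_j+\theta_j(p).
\end{equation}
Taking the largest $j$ with $Y_j^{C_1}<p$, we get $a_p^s\le sp^{-1/(2C_1)}$. This is the first claim.

Each large $p$ therefore satisfies $2s/Y_j<a_p^s\le2s/Y_{j-1}$ for some $j>j_0$. Then either $p\le Y_j$, or \eqref{e:det} applies and $\theta_j(p)>1/Y_j$. So each $j$ arises from $O_\Gamma(Y_j\log Y_j)$ primes, and these have $a_p^{4s}\ll Y_j^{-2}$. The sum over $j$ converges.
\end{proof}

\section{The perfect case III.}\label{s:III}
In this section we build the measure to be sieved. Moduli are square-free, with prime factors exceeding $p_0$. Call a measure $\sigma$ on $\Lambda$ \emph{$q$-flat} if $\pi_q\sigma\le2/|G_q|$ everywhere. Flatness survives convolution with any measure on $\Lambda$, on either side.

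An irreducible representation $\rho$ of $G_q$ has \emph{level $q$} if it is non-trivial on each factor $G_p$. Then $\dim\rho\ge q^{1/2}$, and Plancherel's formula gives the bound of Sarnak and Xue \cite{SX},
\begin{equation}\label{e:SX}
\|\rho(\sigma)\|^2\le q^{-1/2}\,|G_q|\,\|\pi_q\sigma\|_2^2 .
\end{equation}
We use the flattening theorem of Salehi Golsefidy and Varj\'u \cite[Proposition 8]{SV}. It implies that for each $\theta>0$ there is $\theta'>0$, depending only on $\theta$ and $\bH$, with the following property. Let the prime factors of $q$ be large, and let $\tau$ be a measure on $G_q$ with
\begin{equation}\label{e:escape}
\tau(xH)<[G_q:H]^{-\theta}\quad\text{for all $x\in G_q$ and all proper subgroups }H .
\end{equation}
If $\|\tau\|_2>|G_q|^{-1/2+\theta}$, then $\|\tau*\tau\|_2\le\|\tau\|_2^{1+\theta'}$.

\begin{lem}\label{l:mix}
For each $\theta>0$ there is $K=K(\theta,\G^\circ)$ such that, if the prime factors of $q$ are large and $\pi_q\sigma$ satisfies \eqref{e:escape}, then $\sigma^{(K)}$ is $q$-flat.
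\end{lem}
\begin{proof}
We may assume that $\theta\le1/(16(D+1))$. Condition \eqref{e:escape} passes to convolution powers and to divisors $q'>1$ of $q$, and it gives $\|\pi_{q'}\sigma\|_2^2<|G_{q'}|^{-\theta}$. After boundedly many doublings we reach $K_1$ with $\|\pi_{q'}\sigma^{(K_1)}\|_2^2\le|G_{q'}|^{-1+2\theta}$ for all such $q'$. By \eqref{e:SX}, $\|\rho(\sigma^{(K_1)})\|\le q'^{-1/8}$ for $\rho$ of level $q'$. With $K=8(D+3)K_1$, Fourier inversion gives
\[
|G_q|\,\|\pi_q\sigma^{(K)}\|_\infty\le1+\sum_{1<q'\mid q}|G_{q'}|\,q'^{-D-3}\le2.\qedhere
\]
\end{proof}

For two factors, the next lemma is close to results of Golsefidy and Srinivas \cite{GS}. What matters here is the polynomial dependence on the number of factors.

\begin{lem}\label{l:product}
There is $A_0=A_0(\G^\circ)$ with the following property. If $q$ is a product of $w$ large primes and $\sigma$ is $p$-flat for each of them, then $\sigma^{(l)}$ is $q$-flat for all $l\ge w^{A_0}$.
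\end{lem}
\begin{proof}
It suffices to find a constant $K$ such that $\sigma^{(K)}$ is $q$-flat whenever $q=q_1q_2$ and $\sigma$ is both $q_1$-flat and $q_2$-flat. Repeated halving then shows that $l\geq K^{\lceil\log_2w\rceil}$ is enough.

Let $H$ be a proper subgroup of $G_q$. If $H$ projects onto a factor $G_p$, then it contains $G_p$. Otherwise, by Goursat's lemma, a simple quotient of $G_p$ would be a composition factor of a subgroup of $\GL_n(\F_{p'})$ for some $p'\ne p$. By \cite[Theorem 0.2]{LP}, a non-abelian composition factor of such a subgroup has bounded order or is of Lie type in characteristic $p'$. Both are impossible for large $p$.

Let $q'$ be the product of the primes $p\mid q$ such that $H$ does not project onto $G_p$. We have shown that $q'>1$ and $[G_q:H]\le q'^{D+1}$. For $i=1$ or $2$ we have $(q',q_i)\ge q'^{1/2}$, and then the projection of $H$ to $G_{q_i}$ has index at least $q'^{1/4}$. So every coset of $H$ has mass at most $2q'^{-1/4}<[G_q:H]^{-1/(5(D+1))}$. Lemma~\ref{l:mix} applies.
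\end{proof}

Take $\theta$ from Proposition~\ref{p:amp} with $A=2^D(4s+1)$. Call a large prime \emph{good} if $a_p\le p^{-\theta}$, and \emph{bad} otherwise.

\begin{prop}\label{p:primes}
There are $K=K(\G^\circ)$ and $\ve_0>0$ such that the measures $\tau_j=\sigma_j^{(K)}$ have the following properties, for each fixed $e$.
\begin{enumerate}
\item If $p\le Y_j$ is good, then $\tau_j$ is $p$-flat.
\item If $p\le Y_j$ is large, then $b_e(\tau_j,p)\ll_ep^{-\ve_0}$.
\item If $z$ is large, the sum of $b_e(\tau_j,p)$ over the bad primes in $(z,Y_j]$ is $O_{\Gamma,e}(z^{-\ve_0})$.
\end{enumerate}
\end{prop}
\begin{proof}
For good $p$, the measure $\pi_p\sigma_j$ satisfies \eqref{e:escape} with exponent $\theta/(D+2)$. So (1) follows from Lemma~\ref{l:mix}. Part (2) follows from \eqref{e:ba} and Lemma~\ref{l:moment}. For large bad $p$ we apply Proposition~\ref{p:amp} with $\eta=a_p$, and then \eqref{e:ba}. This gives $b_e(\tau_j,p)\ll_ea_p^{4s+1}$, and (3) follows from Lemma~\ref{l:moment}.
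\end{proof}

Let $J$ be large and put $X=Y_J$, so that $Y_{J-i}=X^{2^{-i}}$. Let $l$ be a small multiple of $\log X$, chosen so that $\omega^{(l)}$ has height at most $X^{1/\delta}$ and $2^{-l}\le X^{-2\ve_1}$, with $\ve_1=\ve_1(\Gamma)>0$. Define
\[
\mu=\tau_J*\omega^{(l)}*\tau_J^{(n_0)}*\tau_{J-1}^{(n_1)}*\cdots*\tau_{j_0}^{(n_{J-j_0})},\qquad n_i=8(D+3)\lceil2^{i/2}\rceil .
\]
Since $\sum_in_i2^{-i}$ converges,
\begin{equation}\label{e:height}
\mu\text{ has height at most }X^{C/\delta}.
\end{equation}

Fix an integer $\kappa\ge1$ and put $k_i=6(\kappa+i)+4$. We can choose $1\le i_1\ll\log2\kappa$ such that, for all $i\ge i_1$,
\begin{equation}\label{e:i1}
\sum_{h\ge2i}(k_h+1)2^{-h}\le\frac{2^{-i-4}}{D+1}\qquad\text{and}\qquad\bigl(i(k_{2i}+1)\bigr)^{A_0}\le2^{i/2}.
\end{equation}
Given $\ve>0$, let the \emph{block} $I_i$, for $i\ge0$, consist of the primes $p>p_0$ in $(X^{2^{-i-1}},X^{2^{-i}}]$, omitting the bad primes which exceed $X^\ve$. Call a square-free product $q$ of such primes \emph{admissible} if it has at most one prime factor in $\bigcup_{i<2i_1}I_i$, and at most $k_i+1$ in each $I_i$ with $i\ge2i_1$. Divisors of admissible numbers are admissible.

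\begin{prop}\label{p:level}
There is $\ve=\ve(\Gamma,\kappa)$, with $0<\ve\le\min(\ve_1,2^{-2i_1})$, such that for large $J$ we have $\|\rho(\mu)\|\le X^{-\ve}q^{-D-3}$ for every $\rho$ of admissible level $q>1$.
\end{prop}
\begin{proof}
By (F3), $\|\rho(\omega^{(l)})\|\le X^{-2\ve_1}$. This settles the case $q^{D+3}\le X^{\ve_1}$, so assume that $q^{D+3}>X^{\ve_1}$. Let $I_i$ contain the largest prime factor of $q$. Then
\[
2^{-i-1}\log X\le\log q\le\sum_{h\ge i}(k_h+1)2^{-h}\log X .
\]
So $i$ is bounded in terms of $\ve_1$, $\kappa$ and $D$. Put $i'=\max(i,i_1)$, and take $\ve\le2^{-2i'}$ for all $i$ which can occur.

Write $q=q_1q_2$, where $q_2$ collects the prime factors in the blocks $I_h$ with $h\ge2i'$. By \eqref{e:i1}, $q_2^{D+1}\le q^{1/8}$. The prime factors of $q_1$ lie in $(X^\ve,Y_{J-i}]$, so they are good. There is just one of them if $i<i_1$, and there are at most $i(k_{2i}+1)$ otherwise. By Proposition~\ref{p:primes}, Lemma~\ref{l:product} and \eqref{e:i1}, the measure $\tau=\tau_{J-i}^{(\lceil2^{i/2}\rceil)}$ is $q_1$-flat. Hence $\|\pi_q\tau\|_2^2\le2/|G_{q_1}|$, and \eqref{e:SX} gives
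\[
\|\rho(\tau)\|^2\le2q^{-1/2}|G_{q_2}|\le q^{-1/4}.
\]
Since $\mu$ has the factors $\omega^{(l)}$ and $\tau^{(8(D+3))}$, the proposition follows.
\end{proof}

\begin{cor}\label{c:remainder}
Fix $B>0$. For each prime $p$ in a block, let $\psi_p:G_p\to[0,1]$ have mean $\beta_p\le B/p$. Then
\[
\sum_{q\ \mathrm{admissible}}\Bigl|\int\prod_{p\mid q}\psi_p\,d\mu-\prod_{p\mid q}\beta_p\Bigr|\ll_{B,\ve}X^{-\ve/2}.
\]
\end{cor}
\begin{proof}
For $q'>1$, the function $\prod_{p\mid q'}(\psi_p-\beta_p)$ on $G_{q'}$ involves only representations of level $q'$, and its $\ell^2$-norm is at most $|G_{q'}|^{1/2}$. So for admissible $q'$ its integral is at most $X^{-\ve}q'^{-2}$ in absolute value. Writing $\psi_p=\beta_p+(\psi_p-\beta_p)$ and expanding, we bound the sum by $X^{-\ve}\prod_{p\le X}(1+B/p+p^{-2})$.
\end{proof}

To count prime factors with multiplicity we need some information modulo $p^2$. By (F2), $\pi_{p^2}(\Lambda)=\pi_{p^2}(\Lambda_0)$ is an extension of $G_p$ by the additive group $\hf_p$.

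\begin{lem}\label{l:square}
If $p\le X$ is good, then every left coset in $\pi_{p^2}(\Lambda)$ of a hyperplane of $\hf_p$ has $\mu$-mass at most $2(p^{-1}+X^{-\ve})/|G_p|$.
\end{lem}
\begin{proof}
Let $\xi$ be a character of $\hf_p$, and let $\rho$ be the induced representation of $\pi_{p^2}(\Lambda)$. It has a unit $\xi$-eigenvector $v$ such that $\rho(g)v\perp\rho(g')v$ whenever $g\not\equiv g'\pmod p$. So
\[
\sum_{z\in\hf_p}\pi_{p^2}\mu(xz)\,\xi(z)=\langle\rho(\mu)v,\rho(x)v\rangle .
\]
We have $\mu=\mu'*\omega^{(l)}*\mu''$ with $\mu'$ and $\mu''$ both $p$-flat. By orthogonality, the vectors $\rho(\mu'')v$ and $\rho(\mu')^*\rho(x)v$ have squared norm at most $2/|G_p|$. The sum is therefore at most $2/|G_p|$ in absolute value. If $\xi\ne1$, then $\rho$ has no invariant vector, and (F3) gives an extra factor $X^{-2\ve_1}$. Now average over the $p$ characters which are trivial on the hyperplane.
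\end{proof}

\section{The perfect case IV.}\label{s:IV}
In this section we carry out the sieve. The following lemma is what allows $S_0$ to be independent of $f$.

\begin{lem}\label{l:interp}
Let $\M$ be a $\Q$-subgroup of $\SL_n$, let $Y\subseteq\M(\Q)$ be Zariski dense, and let $d\ge1$. There are $y_1,\dots,y_m\in Y$, a finite set $S_0$ of primes and $\phi_1,\dots,\phi_m\in\Z_{S_0}[\x]_d$ such that $f=\sum_jf(y_j)\phi_j$ on $\M$ for all $f\in\C[\x]_d$. For $S\supseteq S_0$ and $f\in\Q[\x]_d$, the values of $f$ on $\M(\Z_S)$ generate the same $\Z_S$-module as $f(y_1),\dots,f(y_m)$.
\end{lem}
\begin{proof}
By density, evaluations at suitable points $y_j\in Y$ form a basis of the dual of the space of restrictions of $\Q[\x]_d$ to $\M$. Let the $\phi_j$ give the dual basis, and let $S_0$ contain the primes in the denominators of the $y_j$ and $\phi_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:perfect}]
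Apply Lemma~\ref{l:interp} to $\Lambda_0\subseteq\bH$, and enlarge $S_0$ to contain all primes up to $\max(p_0,Cd)$. We may then assume that $f\in\Z_S[\x]_d$, and $f$ is not identically zero on $G_p$ for any $p\notin S$. For these $p$ let $\psi_p$ be the indicator function of $\{f=0\}$ on $G_p$. Its mean satisfies $\beta_p\le Cd/(2p)\le\frac12$, by counting points. We delete the primes of $S$ from the blocks.

Let $V_1,V_2,\dots$ be the components over $\Q$ of the divisor of $f$, repeated according to multiplicity. For large $p$ let $\psi_{p,h}$ be the indicator function on $G_p$ of the reduction of $V_h$, let $\beta_{p,h}$ be its mean, and put $w_p=\sum_h\psi_{p,h}$. By the Lang--Weil estimate \cite{LW} and the prime ideal theorem,
\[
\sum_{z<p\le z^2}|V_h(\F_p)|\,p^{-D}\longrightarrow\log2\qquad(z\to\infty).
\]
So there is an integer $1\le\kappa\ll t$ such that $\sum_{z<p\le z^2}\sum_h\beta_{p,h}\le\kappa$ for large $z$. We use Section~\ref{s:III} with this $\kappa$. Put $\Sigma_i=\sum_{p\in I_i}\beta_p$. For large $J$ we have $\Sigma_i\le\kappa+i$ for all $i$. Indeed, $\Sigma_i\le\kappa$ unless $I_i$ consists of primes below a fixed bound, and for those blocks $i\to\infty$ with $J$.

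\emph{Small primes.} For $i\ge2i_1$ let $\chi_i=\prod_{p\in I_i}(1-\psi_p)$ and $\Pi_i=\prod_{p\in I_i}(1-\beta_p)$. Let $U_i$ be the expansion of $\chi_i$ with the terms involving more than $k_i$ primes removed. Let $E_i$ be the sum of all products of $k_i+1$ distinct $\psi_p$ with $p\in I_i$. As $k_i$ is even, Bonferroni's inequalities give $0\le\chi_i\le U_i\le\chi_i+E_i$. As in \cite{FH}, it follows that $\chi=\prod_{i\ge2i_1}\chi_i$ satisfies
\begin{equation}\label{e:BH}
\prod_iU_i-\sum_hE_h\prod_{i\ne h}U_i\le\chi\le\prod_iU_i .
\end{equation}
Both sides are sums of terms $\pm\prod_{p\mid q}\psi_p$ over distinct admissible $q$. Under the uniform measure on $\prod_pG_p$ the blocks are independent. Since $\Pi_i\ge e^{-2\Sigma_i}$, the mean of $E_i$ is at most
\[
\frac{\Sigma_i^{k_i+1}}{(k_i+1)!}\le e^{e\Sigma_i-k_i-1}\le e^{-i-5}\,\Pi_i ,
\]
and the mean of $U_i$ lies between $\Pi_i$ and $(1+e^{-i-5})\Pi_i$. So the means of both sides of \eqref{e:BH} lie between $0.95\,\Pi$ and $1.05\,\Pi$, where $\Pi=\prod_{i\geq 2i_1}\Pi_i\gg_d(\log X)^{-Cd}$. By Corollary~\ref{c:remainder},
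\begin{equation}\label{e:sifted}
\int\chi\,d\mu\ge0.9\,\Pi .
\end{equation}

\emph{Medium primes.} Let $I=\bigcup_{i<2i_1}I_i$. Multiply the upper bound in \eqref{e:BH} by $\psi_{p,h}$ and sum over $p\in I$. The moduli which occur are still admissible. Applying Corollary~\ref{c:remainder} once for each $h$, we get
\[
\int\chi\sum_{p\in I}w_p\,d\mu\le1.05\,\Pi\cdot2i_1\kappa+o(\Pi)\le3i_1\kappa\,\Pi .
\]
By \eqref{e:sifted} and Markov's inequality, the set
\[
\mathcal A=\Bigl\{\gamma\in\Lambda\Bigm|\chi(\gamma)=1,\ \sum_{p\in I}w_p(\gamma)\le6i_1\kappa\Bigr\}
\]
has $\mu(\mathcal A)\ge0.4\,\Pi$.

\emph{Exceptional sets.} Let $g\in\Z[\x]$ be any polynomial which is not identically zero on $\bH$. We remove three sets from $\mathcal A$, each of mass at most a negative power of $X$.

The first is $\{fg=0\}$. Its mass is bounded by Proposition~\ref{p:primes}(2), with any prime in $(X^{1/2},X]$. The second is the set where $f(\gamma)$ is divisible by a bad prime in $(X^\ve,X]$. Its mass is bounded by Proposition~\ref{p:primes}(3).

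The third is the set where $v_p(f(\gamma))\ne w_p(\gamma)$ for some $p\in I$. The singular locus of the reduced variety $\bigcup V_h$ has dimension at most $D-2$. Its complement in the smooth variety $\bH$ is covered by finitely many open sets, on each of which $f$ is a unit or has the form $u\phi^a$. Here $u$ is a unit, $a$ is the multiplicity of the component concerned, and $\phi$ is a local equation of it with non-vanishing differential. These data have good reduction at large primes. As $\mu$ is $p$-flat, $\pi_p(\gamma)$ lies in the singular locus with probability $O_f(p^{-2})$. Otherwise $v_p(f(\gamma))\ne w_p(\gamma)$ forces $\phi(\gamma)\equiv0\pmod{p^2}$. This confines $\pi_{p^2}(\gamma)$ to one coset of a hyperplane above each of $O_f(p^{D-1})$ points of $G_p$. By Lemma~\ref{l:square}, the third set has mass
\[
\ll_f\sum_{X^\ve<p\le X}(p^{-2}+p^{-1}X^{-\ve})\ll_\ve X^{-\ve}.
\]

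So for large $J$ some $\gamma\in\mathcal A$ in the support of $\mu$ survives, and $g(\gamma)\ne0$. Outside $S$, the number $f(\gamma)$ has at most $6i_1\kappa\ll t\log2t$ prime factors up to $X$. By \eqref{e:height} its numerator is $O_f(X^{Cd/\delta})$, so it has at most $Cd/\delta+1$ prime factors exceeding $X$. Since $g$ was arbitrary, such $\gamma$ are Zariski dense in $\bH$.
\end{proof}

\section{The unipotent case.}\label{s:unip}
In this section we pass from $\bH$ to $\N$, one dimension at a time. The argument is a quantitative form of the fibration in \cite{SS}. We now allow $\bH=1$.

\begin{lem}\label{l:line}
For each $e\ge1$ there is a finite set $S_0$ of primes with the following property. Let $S\supseteq S_0$ be finite, and let $P_1,\dots,P_m\in\Z_S[u]$ have degree at most $e$, with no prime outside $S$ dividing all their coefficients. Then for infinitely many $u\in\Z$,
\[
\Omega_S\bigl(\gcd\nolimits_jP_j(u)\bigr)\ll e\log2e,
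\]
where the implied constant is absolute.
\end{lem}
\begin{proof}
Let $S_0$ contain the primes up to $e$ and the set $S_0(\SL_2(\Z),e)$ of Theorem~\ref{t:perfect}. Write $P_j=PQ_j$, where $P$ is the greatest common divisor in $\Z_S[u]$. The ideal generated by the $Q_j$ contains a non-zero integer. Let $M$ be the product of its prime divisors outside $S$. For each $p\mid M$ there is a residue modulo $p$ at which some $P_j$ is non-zero, since $p>e$. Choose $u_0$ in all these residue classes. For $u\equiv u_0\pmod M$ the numbers $Q_j(u)$ generate $\Z_S$, so $\gcd_jP_j(u)=P(u)$. The function $P(Mx_{12}+u_0)$ is $S$-primitive on $\SL_2$, and its divisor has at most $e$ components. Apply Theorem~\ref{t:perfect} to it with $\Gamma=\SL_2(\Z)$. A Zariski dense set contains infinitely many values of $x_{12}$.
\end{proof}

\begin{prop}\label{p:levi}
Let $\M$ be a connected $\Q$-subgroup of $\G^\circ$ containing $\bH$, such that $\M/\bH$ is unipotent and $\Gamma\cap\M$ is dense in $\M$. For every $d$ there is a finite set $S_0$ such that, for every finite $S\supseteq S_0$ and every $f\in\Q[\x]_d$ which is $S$-primitive on $\M$, the set
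\[
\{\gamma\in\Gamma\cap\M\mid\Omega_S(f(\gamma))\le Cd(\delta^{-1}+\log2d)\}
\]
is Zariski dense in $\M$.
\end{prop}
\begin{proof}
We use induction on $\dim\M/\bH\le n^2$, adding $O(d\log2d)$ to the bound at each step. The case $\M=\bH$ is trivial if $\bH=1$. Otherwise it follows from Theorem~\ref{t:perfect}, as we can take $t\le d\deg\bH$.

If $\M\ne\bH$, there is a surjective $\Q$-homomorphism $\psi:\M\to\G_a$. Its kernel $\M'$ is connected and contains $\bH$. The closure $\M''$ of $\Gamma\cap\M'$ contains $[\M,\M]\supseteq\bH$, so $\M/\M''$ is a vector group. The image of $\Gamma\cap\M$ in it is dense, and is a quotient of a subgroup of $\Q$, so it spans at most a line. Thus $\M''=\M'$, and the induction hypothesis applies to $\M'$.

After rescaling $\psi$ we may choose $\gamma_1\in\Gamma\cap\M$ with $\psi(\gamma_1)=1$. Since $\psi$ maps the unipotent radical of $\M$ onto $\G_a$, there is a rational nilpotent matrix $\xi$ in the Lie algebra of $\M$ with $\psi(\exp u\xi)=u$. Let $y_1,\dots,y_m$ be given by Lemma~\ref{l:interp} for $\Gamma\cap\M'$. Let $S_0$ contain the primes in the denominators of $\Gamma$, $\psi$ and $\exp u\xi$. Let it also contain the sets given by Lemma~\ref{l:interp} for $\M$ and $\M'$, by Lemma~\ref{l:line} with $e=nd$, and by the induction hypothesis. We may then assume that $f\in\Z_S[\x]_d$.

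Put $P_j(u)=f(\exp(u\xi)y_j)\in\Z_S[u]$. The group $\M(\Z_S)$ is the union of the cosets $\exp(u\xi)\M'(\Z_S)$ with $u\in\Z_S$. By Lemma~\ref{l:interp}, the values of $f$ on such a coset have greatest common divisor $c_u=\gcd_jP_j(u)$. As $f$ is primitive, no prime outside $S$ divides all coefficients of the $P_j$. By Lemma~\ref{l:line}, $\Omega_S(c_u)\ll d\log2d$ for infinitely many $u\in\Z$. For such $u$ the coset is $\gamma_1^u\M'(\Z_S)$. So $y\mapsto f(\gamma_1^uy)/c_u$ has degree at most $d$ and is $S$-primitive on $\M'$. By induction, the closure of our set contains $\gamma_1^u\M'$. Infinitely many of these fibres are dense in $\M$.
\end{proof}

\section{The general case.}
\begin{proof}[Proof of Theorem~\ref{t:general}]
The lower bound holds because $f^\flat(\gamma)$ divides $f(\gamma)$. For the upper bound we may assume that $r^\flat(\Gamma,f)$ is finite. The group $\G^\circ/\bH$ is connected and solvable, so it can be put in triangular form. Its diagonal entries are characters, which are trivial on $\N$. So $\N/\bH$ is unipotent, and Proposition~\ref{p:levi} applies to $\N$. Take $S$ large enough for that proposition, for Lemma~\ref{l:interp} applied to $\Gamma\cap\N$, and for the set
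\[
Y=\{\gamma\in\Gamma\mid\Omega_S(f^\flat(\gamma))\le r^\flat(\Gamma,f)\}
\]
to be dense in $\G$. For $\gamma\in Y$, the polynomial $y\mapsto f(\gamma y)/f^\flat(\gamma)$ is $S$-primitive on $\N$. So the elements of $\gamma(\Gamma\cap\N)$ at which $f$ has at most $r^\flat(\Gamma,f)+Cd(\delta^{-1}+\log2d)$ prime factors outside $S$ are dense in $\gamma\N$. The union of these cosets contains $Y$, and the upper bound follows.

Now suppose that $f$ vanishes identically on no coset of $\N$. With $y_j\in\Gamma\cap\N$ as in Lemma~\ref{l:interp}, the functions $g\mapsto f(gy_j)$ have no common zero on $\G(\C)$. By the Nullstellensatz, $\sum_jh_j(g)f(gy_j)=1$ on $\G$ for some $h_j\in\Q[\x]$. If $S$ contains the primes in their denominators, then $f^\flat(\gamma)$ is a unit for every $\gamma\in\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:orbit}]
Here $\N=\G^\circ$. The closures of the sets $g\G^\circ v$ are the irreducible components of $\Zcl(\cO)$. So the polynomial $g\mapsto f(gv)$, which has degree at most $d$, vanishes identically on no coset of $\N$. Apply Theorem~\ref{t:general} to it. The map $g\mapsto gv$ takes a dense subset of $\G$ to a dense subset of $\Zcl(\cO)$.
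\end{proof}

\section{The toric case.}
\begin{proof}[Proof of Theorem~\ref{t:iff}]
Let $\Gamma'$ have finite index in $\Gamma$. Its closure has identity component $\G^\circ$. Every element of $\Gamma^\circ$ of height at most $T$ is the product of one of finitely many coset representatives and an element of $\Gamma'\cap\G^\circ$ of height $O_{\Gamma'}(T)$. Hence $\delta(\Gamma')=\delta(\Gamma)$. So (1) implies (2) by Theorem~\ref{t:general}.

Conversely, let $\chi$ be a non-trivial character of $\G^\circ$, defined over a number field $F$. Let $f\in\Q[\G]$ equal the norm $N_{F/\Q}(\chi-1)$ on $\G^\circ$, and equal $1$ on the other components. It vanishes identically on no component. The group $\Delta=\chi(\Gamma^\circ)\subseteq F^\times$ is finitely generated, so for each $m\ge1$ the subgroup
\[
\Gamma_m=\{\gamma\in\Gamma^\circ\mid\chi(\gamma)=x^{2^m}\text{ for some }x\in\Delta\}
\]
has finite index in $\Gamma$. We claim that $r(\Gamma_m,f)>m$.

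Let $S$ be any finite set of primes. Enlarging $S$ can only decrease $\Omega_S$, so we may assume that $\Delta$ consists of $S$-units. If $\chi(\gamma)=x^{2^m}$, then
\[
f(\gamma)=N_{F/\Q}(x-1)\prod_{i=0}^{m-1}N_{F/\Q}(x^{2^i}+1).
\]
Each of these $m+1$ factors lies in $\Z_S$. By the theorem of Siegel and Mahler, the equation $u+u'=1$ has finitely many solutions in $S$-units of $F$. So each factor is a unit of $\Z_S$ for only finitely many $x\in\Delta$. Therefore $\chi$ takes finitely many values on $\{\gamma\in\Gamma_m\mid\Omega_S(f(\gamma))\le m\}$, and this set is not dense in $\G^\circ$. This proves the claim, and (2) fails.
\end{proof}

\begin{thebibliography}{BGT}
\bibitem[BB1]{BB1} O. Becker and E. Breuillard, \emph{Uniform spectral gaps, non-abelian Littlewood--Offord and anti-concentration for random walks}, arXiv:2512.15364.
\bibitem[BB2]{BB2} O. Becker and E. Breuillard, \emph{Uniform expansion in finite groups of Lie type}, arXiv:2608.00755.
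\bibitem[BG]{BG} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\F_p)$}, Ann. of Math. 167 (2008).
\bibitem[BGS]{BGS} J. Bourgain, A. Gamburd and P. Sarnak, \emph{Affine linear sieve, expanders, and sum-product}, Invent. Math. 179 (2010).
\bibitem[BK]{BK} J. Bourgain and A. Kontorovich, \emph{The affine sieve beyond expansion I: thin hypotenuses}, arXiv:1307.3535.
\bibitem[Br]{Br} E. Breuillard, \emph{A strong Tits alternative}, arXiv:0804.1395.
\bibitem[BrG]{BrG} E. Breuillard and A. Gamburd, \emph{Strong uniform expansion in $\SL(2,p)$}, Geom. Funct. Anal. 20 (2010).
\bibitem[BGT]{BGT} E. Breuillard, B. Green and T. Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. 21 (2011).
\bibitem[CM]{CM} I. Calder\'on and M. Magee, \emph{Explicit spectral gap for Schottky subgroups of $\SL(2,\Z)$}, arXiv:2303.17950.
\bibitem[FH]{FH} K. Ford and H. Halberstam, \emph{The Brun--Hooley sieve}, J. Number Theory 81 (2000).
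\bibitem[Ga]{Ga} A. Gamburd, \emph{On the spectral gap for infinite index ``congruence'' subgroups of $\SL_2(\Z)$}, Israel J. Math. 127 (2002).
\bibitem[GS]{GS} A. S. Golsefidy and S. Srinivas, \emph{Random walks on direct products of groups}, J. Eur. Math. Soc.
\bibitem[HR]{HR} H. Halberstam and H.-E. Richert, \emph{Sieve methods}, Academic Press, 1974.
\bibitem[He]{He} J. Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. 24 (1983).
\bibitem[KL]{KL} A. Kontorovich and J. Lagarias, \emph{On toric orbits in the affine sieve}, arXiv:1808.03235.
\bibitem[LS]{LS} V. Landazuri and G. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974).
\bibitem[LW]{LW} S. Lang and A. Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. 76 (1954).
\bibitem[LP]{LP} M. Larsen and R. Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. 24 (2011).
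\bibitem[Ma]{Ma} M. Magee, \emph{Quantitative spectral gap for thin groups of hyperbolic isometries}, arXiv:1112.2004.
\bibitem[NS]{NS} A. Nevo and P. Sarnak, \emph{Prime and almost prime integral points on principal homogeneous spaces}, Acta Math. 205 (2010).
\bibitem[No]{No} M. Nori, \emph{On subgroups of $\GL_n(\F_p)$}, Invent. Math. 88 (1987).
\bibitem[PS]{PS} L. Pyber and E. Szab\'o, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. 29 (2016).
\bibitem[SG]{SG} A. Salehi Golsefidy, \emph{Super-approximation, II: the $p$-adic and bounded power of square-free integers cases}, J. Eur. Math. Soc. 21 (2019); arXiv:1602.00409.
\bibitem[SS]{SS} A. Salehi Golsefidy and P. Sarnak, \emph{The affine sieve}, J. Amer. Math. Soc. 26 (2013); arXiv:1109.6432.
\bibitem[SV]{SV} A. Salehi Golsefidy and P. Varj\'u, \emph{Expansion in perfect groups}, Geom. Funct. Anal. 22 (2012); arXiv:1108.4900.
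\bibitem[SX]{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).
\bibitem[T]{T} T. Tao, \emph{Expansion in finite simple groups of Lie type}, Graduate Studies in Mathematics 164, Amer. Math. Soc., 2015.
\end{thebibliography}
\end{document}
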